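\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PR}{\operatorname{PR}}
\newcommand{\cond}{\operatorname{cond}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Localization of the eigenvectors of the Hatano--Nelson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

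\begin{abstract}
We study the Hatano--Nelson operator, a random Schr\"odinger operator on a ring of $n$ sites with an imaginary vector potential. In a strong enough field, part of its spectrum moves to curves in the complex plane, and the corresponding states are usually called delocalized. Silvestrov predicted in 1998 that they remain localized. We prove this prediction. For any bounded nonconstant i.i.d.\ potential, real or complex, and any field, with high probability every eigenvector is concentrated on $O(\log^5n)$ sites.

For real potentials we describe the eigenvectors along the curves more precisely. A typical one lives on a bounded number of sites, and its log-modulus converges after rescaling to a Brownian bridge. Away from the real axis all of them pile up on one set of polylogarithmic size, whereas the product of a left and a right eigenvector is spread over the whole ring.
\end{abstract}

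\maketitle
\tableofcontents

\section{Introduction}

The eigenvectors of a selfadjoint random Schr\"odinger operator in one dimension are well understood. However weak the disorder, they are exponentially localized \cite{KS80}, even if the potential takes only two values \cite{CKM87}. Much less is known without selfadjointness. The eigenvectors need not be orthogonal, the left and right ones differ, and the spectral theorem is no longer available.

The basic nonselfadjoint example was introduced by Hatano and Nelson \cite{HN96} to describe the depinning of flux lines in a superconductor. It acts on functions on the ring $\Z/n\Z$ by
\begin{equation}\label{e:H}
(H_{n,g}\psi)(x)=e^{g}\psi(x+1)+e^{-g}\psi(x-1)+V_x\psi(x),
\end{equation}
where the $V_x$ are i.i.d.\ and $g\in\R$ is the strength of an imaginary vector potential. They observed that part of the spectrum leaves the real axis when $g$ exceeds a critical value, and interpreted this as a delocalization transition. The model has since become the reference example of such a transition in one dimension; see the review \cite{KR26}.

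For real potentials, the eigenvalues are described by a rigorous theory, in terms of the Lyapunov exponent $\gamma(z)$ of the selfadjoint operator. Goldsheid and Khoruzhenko showed that the nonreal eigenvalues accumulate on the curves $\{\gamma(z)=g\}$ \cite{GK00}, where they are regularly spaced \cite{GK03}. Goldsheid and Sodin \cite{GS18} proved that in the region $\gamma>g$ the eigenvalues stay real and exponentially close to those of $H_{n,0}$.

The nature of the eigenvectors on the curves has been debated since the model appeared. From a WKB computation at weak disorder and from numerics, Silvestrov \cite{Si98} argued that they are not extended at all. According to him, $\log|\psi|$ behaves like a Brownian path, $|\psi|$ decays like $e^{-c\sqrt d}$ at distance $d$ from its maximum, and different eigenvectors sit at the same place. Hatano and Nelson \cite{HN98} stressed that the product of the left and right eigenvectors is nevertheless extended. Recently Li, Zhang and Zhang \cite{LZZ26} returned to the question with a long wavelength approximation. Their simulations show participation ratios independent of $n$, also for complex potentials.

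To our knowledge, none of these statements has been proved for \eqref{e:H}. Eigenvectors have been examined in variants where they are explicit products, such as bidiagonal matrices \cite{TCE01} or chains with a random field and no potential \cite{Lo25}. Rigorous localization results also exist for a different ensemble, Toeplitz matrices with a small full random perturbation \cite{BVZ23}.

In this article we prove the localization predicted by Silvestrov, as well as the extension of the product, at arbitrary disorder and without any regularity of the law of the potential. Our first bound covers every eigenvector. This includes those near the transition and those of complex potentials, where the WKB argument of \cite{Si98} does not apply.

\subsection{The results in a simple model case}
Take $g=1$, and let the $V_x$ be independent symmetric signs. The number of sites occupied by a vector is commonly measured by its \emph{participation ratio}
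\[
\PR(\psi)=\|\psi\|_2^4/\|\psi\|_4^4\in[1,n].
\]
Without disorder there is a basis of plane waves, for which $\PR=n$.

The gauge transformation $u(x)=e^{gx}\psi(x)$ turns $H_{n,g}\psi=z\psi$ into
\begin{equation}\label{e:u}
u(x+1)+u(x-1)+V_xu(x)=zu(x),\qquad u(x+n)=e^{gn}u(x).
\end{equation}
A growing solution of the recursion has growth rate $\gamma(z)$. On the curve $\gamma(z)=g$ the factor $e^{-gx}$ cancels this growth, so $\psi$ has no exponential trend. It does not cancel the fluctuations of $\log|u(x)|$, which are of size $\sqrt x$. These fluctuations confine $\psi$ near the top of a random walk, much as a diffusion in a random environment is confined near the bottom of a valley \cite{Go84}.

In our example $\gamma(0)\le\log\frac{1+\sqrt5}2<1$, and $\gamma$ increases to infinity along the positive imaginary axis. This half-axis therefore contains one point $z_0$ with $\gamma(z_0)=1$.

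\subsection{The Brownian bridge}
Let $(W_t)$ be a standard Brownian motion. The bridge $\beta_t=W_t-tW_1$, $t\in[0,1]$, is a continuous function on the circle $\R/\Z$. Almost surely it reaches its maximum at a single point, and its minimum at another one. Its range $\max\beta-\min\beta$ follows Kuiper's law. We can now state our results for the model case.

\begin{thm}[Random signs]\label{t:model}
With probability tending to one, every eigenvector of $H_{n,1}$ satisfies $\PR(\psi)\le C\log^5n$. If $\psi_n$ belongs to an eigenvalue closest to $z_0$, then the sequence $\PR(\psi_n)$ is tight, and for some $\sigma>0$,
\[
\frac1{\sqrt n}\log\Big|\frac{\psi_n(nt)}{\psi_n(0)}\Big|\ \xrightarrow{\ d\ }\ \sigma\beta_t\qquad\text{in }C[0,1].
\]
\end{thm}

Here and below, such a function of $t$ is interpolated linearly between the points of $n^{-1}\Z$. Theorem~\ref{t:model} is a special case of Theorems~\ref{t:all}, \ref{t:bridge} and \ref{t:decay}.

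\section{Main results -- general setting}

\subsection{The operator}
We assume throughout that
\begin{equation}\label{HYP}
\text{the $V_x$ are i.i.d., and their law $\nu$ on $\C$ is compactly supported and not a Dirac mass.}\tag{HYP}
\end{equation}
A right eigenvector solves $H_{n,g}\psi=\lambda\psi$, and a left eigenvector solves $H_{n,g}^{T}\varphi=\lambda\varphi$. Note that $H_{n,g}^T=H_{n,-g}$. For $K>0$ we write
\[
S_K(\psi)=\{x\in\Z/n\Z:\ |\psi(x)|\ge e^{-K}\|\psi\|_\infty\}.
\]
The transfer matrices of \eqref{e:u} are
\[
A_x(z)=\begin{pmatrix}z-V_x&-1\\1&0\end{pmatrix},\qquad T_{[a,b)}=A_{b-1}\cdots A_a,\qquad T_t=T_{[0,t)}.
\]
They propagate the vectors $U_x=(u(x),u(x-1))^T$. For an infinite i.i.d.\ sequence $(V_x)$, the Lyapunov exponent is $\gamma(z)=\lim t^{-1}\E\log\|T_t(z)\|$.

\subsection{Localization of all the eigenvectors}

\begin{thm}\label{t:all}
Assume \eqref{HYP}, and fix $g_0,\kappa>0$. There is $C>0$ such that, for $n$ large, the following holds with probability at least $1-n^{-\kappa}$. For every $g\in[-g_0,g_0]$, every right or left eigenvector $\psi$ of $H_{n,g}$ and every $K\ge\log n$,
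\begin{equation}\label{e:all}
\#S_K(\psi)\le CK^2\log^3n .
\end{equation}
\end{thm}

Take $K=\log n$. The Cauchy--Schwarz inequality gives $\|\psi\|_2^2\le(\sqrt{\#S_K(\psi)}+1)\|\psi\|_4^2$, so every eigenvector satisfies
\[
\PR(\psi)\le C\log^5n .
\]
Thus no value of the field produces an extended eigenvector, nor even one spread over $n^\varepsilon$ sites. The power $K^2$ in \eqref{e:all} is optimal: for the eigenvectors of Theorem~\ref{t:bridge} below, $S_K(\psi)$ is the whole ring when $K$ is a large multiple of $\sqrt n$, with probability close to one. We do not expect the power of $\log n$ to be optimal.

\subsection{The eigenvectors on the spectral curves}
In this subsection we make the additional assumption
\begin{equation}\label{REAL}
\nu\text{ is supported in }\R,\qquad g>0.\tag{REAL}
\end{equation}
The spectrum is then symmetric under conjugation, and we consider the upper curves
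\[
\Gamma_g=\{z:\ \Ima z>0,\ \gamma(z)=g\}.
\]
They are nonempty as soon as $g>\min_\R\gamma$. We start with the quantity which is indeed extended, as claimed in \cite{HN98}. The statement is deterministic.

\begin{prop}\label{p:product}
For $\eta>0$ there is $C>0$ such that every eigenvalue with $|\Ima\lambda|\ge\eta$ is simple, and its eigenvectors satisfy
\[
\frac1{Cn}\le\frac{|\varphi(x)\psi(x)|}{|\sum_y\varphi(y)\psi(y)|}\le\frac Cn\qquad\text{for all }x.
\]
\end{prop}

\subsubsection{The macroscopic profile}
Fix $z_0\in\Gamma_g$. Let $\lambda_n$ be an eigenvalue closest to $z_0$, with right and left eigenvectors $\psi_n,\varphi_n$. Its condition number is $\cond(\lambda_n)=\|\varphi_n\|_2\|\psi_n\|_2/|\sum_x\varphi_n(x)\psi_n(x)|$. With probability tending to one, $\lambda_n$ is simple and these vectors vanish nowhere; the quantities below may be defined arbitrarily otherwise.

\begin{thm}\label{t:bridge}
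Assume \eqref{HYP} and \eqref{REAL}. There is $\sigma=\sigma(z_0)>0$ such that
\[
\frac1{\sqrt n}\Big(\log\Big|\frac{\psi_n(nt)}{\psi_n(0)}\Big|,\ \log\Big|\frac{\varphi_n(nt)}{\varphi_n(0)}\Big|\Big)\ \xrightarrow{\ d\ }\ (\sigma\beta_t,-\sigma\beta_t)\qquad\text{in }C[0,1]^2 .
\]
Moreover, $n^{-1/2}\log\cond(\lambda_n)\xrightarrow{d}\sigma(\max\beta-\min\beta)$.
\end{thm}

The right eigenvector thus peaks at the maximum of the bridge and the left one at its minimum. This separation causes a spectral instability of size $e^{c\sqrt n}$.

\subsubsection{The microscopic decay}
Let $x_n$ be a site where $|\psi_n|$ is maximal.

\begin{thm}\label{t:decay}
Assume \eqref{HYP} and \eqref{REAL}. For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for $n$ large, with probability at least $1-\varepsilon$ we have for all $x$
\[
|\psi_n(x)|\le C_\varepsilon\,|\psi_n(x_n)|\,\exp\Big(-\frac{\sqrt d}{\log^2(2+d)}\Big),\qquad d=\operatorname{dist}(x,x_n).
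\]
In particular the sequence $\PR(\psi_n)$ is tight.
\end{thm}

By Theorem~\ref{t:bridge}, $\sqrt d$ cannot be replaced by a larger power of $d$.

\subsubsection{A common localization set}

\begin{thm}\label{t:common}
Assume \eqref{HYP} and \eqref{REAL}, and fix $\eta,\kappa>0$. With probability tending to one, there is a set of at most $\log^5n$ sites which contains $S_{\kappa\log n}(\psi)$ for every right eigenvector $\psi$ whose eigenvalue satisfies $|\Ima\lambda|\ge\eta$.
\end{thm}

If $\Gamma_g$ meets $\{\Ima z>\eta\}$, the number of these eigenvectors is of order $n$ \cite{GK00}. Such a pile-up is impossible for an orthogonal family.

\subsection{Outline of the proofs}
The main difficulty is that an eigenvalue depends on the potential, so that results on random matrix products at a fixed energy do not apply to its eigenvector.

The fixed energy estimates come first. In Section~\ref{s:transfer} we approximate $\log\|T_t(z)v\|$ by a martingale, uniformly in $z$. This follows the classical methods of Le Page \cite{LP82} and Gordin \cite{Gor69}; we give proofs because we need uniformity and a positive variance for complex $z$ and $\nu$. In Section~\ref{s:mart} we show that such a martingale is rarely close to its maximum.

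We then remove the dependence on the eigenvalue in two ways. In Section~\ref{s:all} we show that, at each dyadic scale, no energy is exceptional for more than $O(\log n)$ intervals. The argument combines the symmetrization of Vapnik and Chervonenkis \cite{VC71} with a semialgebraic count, a tool used to eliminate the energy in quasiperiodic problems \cite{BG00}. In Section~\ref{s:curves} the energy stays away from the real axis. The random walk then depends harmonically on $z$, and the eigenvalue can be replaced by a deterministic point.

The letters $c,C$ denote positive constants which may change from line to line and never depend on $n$.

\section{Transfer matrices}\label{s:transfer}

In this section $(V_x)_{x\in\Z}$ is i.i.d., and $z$ ranges over a fixed closed disc $\D$. All constants are uniform in $z\in\D$. Choose $\Lambda\ge2$ with $\|A_x(z)^{\pm1}\|\le\Lambda$. On $\C P^1$ we use the distance $d(v,w)=|\det(v,w)|/(\|v\|\|w\|)\le1$. With $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ we have $A_x^{-1}=JA_xJ$. Hence
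\begin{equation}\label{e:refl}
\big(T_{[x-t,x)}^{-1}\big)_{t\ge0}\ \text{ has the same law as }\ (JT_tJ)_{t\ge0}.
\end{equation}

\subsection{Uniform growth}
We use Furstenberg's theorem in the following form \cite{Fu63}, \cite[Chapter 4]{BQ16}. Consider a compactly supported law on $SL_2(\C)$, whose support generates an unbounded group preserving no nonempty finite subset of $\C P^1$. Then $\gamma>0$, and $t^{-1}\E\log\|T_tv\|\to\gamma$ uniformly over unit vectors $v$.

Fix two points $\omega_1\ne\omega_2$ in the support of $\nu$, and let $B_1,B_2$ be the corresponding values of $A_0(z)$. Then
\[
B_1B_2^{-1}=\begin{pmatrix}1&\omega_2-\omega_1\\0&1\end{pmatrix},\qquad
B_2^{-1}B_1=\begin{pmatrix}1&0\\\omega_1-\omega_2&1\end{pmatrix}.
\]
Each of these matrices has a single finite orbit in $\C P^1$, its fixed point, and the two fixed points differ. So the theorem applies for every $z\in\C$.

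\begin{lem}\label{l:growth}
There are $\alpha\in(0,1]$ and $c,C>0$ such that, for all unit vectors $v,w$ and all $t\geq 0$,
\begin{equation}\label{e:neg}
\E\|T_tv\|^{-2\alpha}\le Ce^{-ct},
\end{equation}
\begin{equation}\label{e:angle}
\PP\big[d(T_tw,v)\le\Lambda^{-t}\big]\le Ce^{-ct}.
\end{equation}
\end{lem}

\begin{proof}
By Furstenberg's theorem and continuity, each point of $\D$ has a neighbourhood on which $\inf_v\E\log\|T_Nv\|\ge1$ for some $N$. By independence this inequality persists for the multiples of $N$. By compactness, one $N$ works on all of $\D$. Since $e^{-s}\le1-s+s^2$ for $|s|\le1$, we get for small $\alpha$
\[
\E\|T_Nv\|^{-2\alpha}\le1-2\alpha+(2\alpha N\log\Lambda)^2\le1-\alpha .
\]
Iterating gives \eqref{e:neg}.

Suppose that $\|T_tw\|\ge1$ and $d(T_tw,v)\le\Lambda^{-t}$. Decompose $v$ along $w'=T_tw/\|T_tw\|$ and its orthogonal complement. This gives $\|T_t^{-1}v\|\le\|T_t^{-1}w'\|+\Lambda^{-t}\Lambda^t\le2$. The probability in \eqref{e:angle} is thus at most $\PP[\|T_tw\|<1]+\PP[\|T_t^{-1}v\|\le2]$. Both terms are exponentially small, by \eqref{e:neg} and \eqref{e:refl}.
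\end{proof}

\subsection{Approximation by a martingale}

\begin{defn}
A real martingale $(M_t,\cF_t)_{t\ge0}$ with $M_0=0$ is \emph{diffusive}, with constants $(b_0,N,c_0)$, if for all $t$
\[
|M_{t+1}-M_t|\le b_0,\qquad \E\big[(M_{t+N}-M_t)^2\,\big|\,\cF_t\big]\ge c_0>0 .
\]
\end{defn}

In that case $-M$ is diffusive with the same constants. So is $(M_{\tau+t}-M_\tau)_{t\ge0}$, conditionally on $\cF_\tau$, for any finite stopping time $\tau$.

\begin{prop}\label{p:mart}
The function $\gamma$ is continuous. For $z\in\D$ and a unit vector $v$, there is a diffusive martingale for $\cF_t=\sigma(V_0,\dots,V_{t-1})$, with constants independent of $z$ and $v$, such that
\begin{equation}\label{e:mart}
\big|\log\|T_tv\|-t\gamma(z)-M_t\big|\le C\qquad\text{for all }t .
\end{equation}
Moreover $(n^{-1/2}M_{ns})_{s\in[0,1]}\xrightarrow{d}\sigma(z)W$, with $\sigma(z)>0$.
\end{prop}

\begin{proof}
1. \emph{Construction.} Let $Qf(v)=\E f(A_0v)$ for functions on $\C P^1$. For unit vectors we have $d(T_tv,T_tw)=d(v,w)/(\|T_tv\|\|T_tw\|)$. By \eqref{e:neg} and Cauchy--Schwarz,
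\[
\E\,d(T_tv,T_tw)\le\E\,d(T_tv,T_tw)^\alpha\le Ce^{-ct}.
\]
So the oscillation of $Q^tf$ decays exponentially when $f$ is Lipschitz. As the intervals $[\min Q^tf,\max Q^tf]$ are nested, $Q^tf$ converges exponentially fast to a constant. By density, $Q^tf$ converges uniformly to a constant for every continuous $f$.

Take $f(v)=\E\log(\|A_0v\|/\|v\|)$. Since $\sum_{s<t}Q^sf(v)=\E\log\|T_tv\|$ for unit $v$, the constant is $\gamma(z)$. The convergence is uniform in $z$, so $\gamma$ is continuous. The function $h=\sum_{t\ge0}(Q^tf-\gamma)$ is continuous in $(z,v)$ and solves $h-Qh=f-\gamma$. Therefore
\[
M_t=\log\|T_tv\|-t\gamma+h(T_tv)-h(v)
\]
is a martingale with bounded increments, and it satisfies \eqref{e:mart}.

2. \emph{Positivity of the variance.} Put $q_N(z,v)=\E M_N^2$, and suppose that for some $(z,v)$ it vanishes for all $N$. By continuity, $\log\|Tv\|=\gamma|T|+O(1)$ for every word $T$ in $B_1,B_2$, where $|T|$ is the length of the word. We have $\det(B_1v,B_2v)=(\omega_2-\omega_1)v_1^2$, and if $v_1=0$ then $B_1v$ has a nonzero first coordinate. Hence two words send $v$ to independent vectors, and so $\log\|T\|=\gamma|T|+O(1)$ for all words. By Gelfand's formula, every word $T$ has spectral radius $e^{\gamma|T|}$.

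Let $\xi_i^{\pm1}$ be the eigenvalues of $B_i$, with $|\xi_1|=|\xi_2|=e^\gamma>1$. Let $P$ be the spectral projection of $B_1$ for $\xi_1$. For fixed $j\ge0$,
\[
|\tr(PB_2^j)|=\lim_{k\to\infty}|\xi_1|^{-k}\,|\tr(B_1^kB_2^j)|=|\xi_2|^j .
\]
On the other hand $\tr(PB_2^j)=(1-p)\xi_2^j+p\,\xi_2^{-j}$, where $p=\tr(PP')$ and $P'$ is the spectral projection of $B_2$ for $\xi_2^{-1}$. Thus $|1-p+p\,\xi_2^{-2j}|^2=1$ for all $j\ge0$. Expanding, we get a linear relation between the geometric sequences of ratios $1$, $\xi_2^{-2}$, $\bar\xi_2^{-2}$ and $|\xi_2|^{-4}$. The last ratio differs from the other three, so its coefficient $|p|^2$ vanishes.

However, an eigenvalue $\xi$ of $B_i$ has right eigenvector $(\xi,1)^T$ and left eigenvector $(\xi,-1)$. This gives
\[
p=\frac{(\xi_1-\xi_2)^2}{(\xi_1^2-1)(1-\xi_2^2)},
\]
which is nonzero because $\xi_i+\xi_i^{-1}=z-\omega_i$. This is a contradiction.

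The open sets $\{q_N>0\}$ therefore increase with $N$ and cover the compact set $\D\times\C P^1$. So $q_N\ge c_0>0$ everywhere for some $N$. By the Markov property, $M$ is diffusive.

3. \emph{Invariance principle.} The conditional variance of $M_{t+1}-M_t$ is $q_1(z,T_tv)$. By step 1, $Q^tq_1$ converges uniformly to a constant $\sigma^2$. Hence $\E[(q_1(z,T_sv)-\sigma^2)(q_1(z,T_{s+t}v)-\sigma^2)]\to0$ as $t\to\infty$, uniformly in $s$. The time averages of the conditional variances thus converge to $\sigma^2$ in $L^2$, and $\sigma^2=\lim\E M_t^2/t\ge c_0/N$. For a martingale with bounded increments, this convergence implies the invariance principle \cite{Br71}.
\end{proof}

\section{Maxima of diffusive martingales}\label{s:mart}

Here $M$ is a diffusive martingale, and all constants may depend on $(b_0,N,c_0)$.

\subsection{The number of near maxima}
The next estimate is uniform in the drift. This is what allows us to treat the two sides of the transition at once.

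\begin{lem}\label{l:near}
There is $C>0$ such that the following holds for $n\ge3$, $\ell\le n$, $K\ge1$ and $\mu\in\R$. If $X_t=M_t+\mu t$, then with probability at least $1-n^{-3}$,
\[
\#\Big\{0\le t\le\ell:\ X_t\ge\max_{0\le t'\le\ell}X_{t'}-K\Big\}\le CK^2\log n .
\]
\end{lem}

\begin{proof}
Let $\theta$ be the exit time of $M$ from $(-L,L)$, with $L=4(K+b_0)$. Stopping the submartingale $M_{kN}^2-c_0k$ at $k=\lceil\theta/N\rceil$ gives $\E\theta\le C_1K^2$, and we may take $C_1\ge1$. Since $\E M_\theta=0$, the exit is through the top with probability at least $L/(2L+b_0)\ge4/9$. Put $s=\lceil9C_1K^2\rceil$. By Markov's inequality, $M$ reaches $L$ within $s$ steps with probability at least $1/3$. The same is true for its increments after any stopping time.

Suppose first that $|\mu|\le K/s$. After any stopping time, with conditional probability at least $1/3$, the process $X$ rises by at least $L-K>K+1$ within $s$ steps. Fix $h\in\Z$. Let $\tau_1$ be the first time when $X_t\ge h-K-1$, and let $\tau_{i+1}$ be the first such time $t\ge\tau_i+s$. Assume that $X\le h$ on $[0,\ell]$, and that $X_t\ge h-K-1$ for more than $ks$ times $t\le\ell$. Then $\tau_{k+1}\le\ell$, and the rise failed to occur after each of $\tau_1,\dots,\tau_k$. This has probability at most $(2/3)^k$. The integer $h=\lceil\max X\rceil$ takes at most $Cn$ values, so we conclude with $k=\lceil C\log n\rceil$.

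Suppose now that $|\mu|>K/s$. For $t-t'\ge C_2s\log n$, Azuma's inequality gives
\[
\PP\big[|M_t-M_{t'}|\ge\tfrac12|\mu|(t-t')\big]\le2\exp\Big(-\frac{C_2K^2\log n}{8b_0^2s}\Big)\le n^{-6},
\]
if $C_2\geq 2$ is large enough. Outside these events, $|X_t-X_{t'}|>K$ for all such pairs in $[0,\ell]$. The set in the statement then has diameter at most $C_2s\log n$.
\end{proof}

\subsection{Staying below a moving barrier}

\begin{lem}\label{l:barrier}
There are $c_1,C>0$ with the following property. If $f:\{0,\dots,\ell\}\to[1,\infty)$ is nondecreasing and
\begin{equation}\label{e:slow}
\sum_{t=1}^\ell\frac{f(t)-f(t-1)}{\sqrt t}\le c_1,
\end{equation}
then $\PP[M_t\le f(t)\text{ for all }t\le\ell]\le Cf(0)/\sqrt\ell$.
\end{lem}

\begin{proof}
Restricting to times divisible by $N$ multiplies the sum in \eqref{e:slow} by at most $\sqrt N$. So we may assume $N=1$, and also $c_1\le1$. Let $\tau$ be the first time when $M_t>f(t)$, and set
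\[
p_t=\PP[\tau>t],\qquad P=\max_{0\le t\le\ell}\sqrt{t+1}\,p_t,\qquad m=f(0)+b_0+c_1P .
\]
The process $Y_s=f(s)+b_0-M_s$ is nonnegative for $s\le\tau$.

Fix $1\le t\le\ell$. Let $\rho$ be the minimum of $\tau$, $t$, and the first time when $Y_s\ge\sqrt t$. By optional stopping and \eqref{e:slow},
\[
\E Y_\rho\le f(0)+b_0+\sum_{s=1}^t\big(f(s)-f(s-1)\big)p_{s-1}\le m .
\]
Assume that $Y_0<\sqrt t$. Since $f(s)-f(s-1)\le\sqrt s$, we have $0\le Y_\rho\le C\sqrt t$. On $\{\rho\ge s\}$ we have $Y_{s-1}\ge0$, and therefore $\E[Y_s^2-Y_{s-1}^2\,|\,\cF_{s-1}]\ge c_0$. It follows that $c_0\E\rho\le\E Y_\rho^2\le C\sqrt t\,m$, whence
\[
p_t\le\PP[\rho=t]+\PP[Y_\rho\ge\sqrt t]\le Cm/\sqrt t .
\]
This bound is trivial if $Y_0\ge\sqrt t$. We obtain $P\le C(f(0)+b_0+c_1P)$, with $C$ independent of $c_1$. Taking $c_1\le1/(2C)$ ends the proof.
\end{proof}

\section{Localization of all the eigenvectors}\label{s:all}

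We prove Theorem~\ref{t:all}. Choose $\D$ so that it contains the spectrum of $H_{n,g}$ for all $|g|\le g_0$ and all potentials. Fix an integer $K$ with $\log n\le K\le n$.

Let $I=\{a,\dots,b\}\subset[0,n)$ and $(z,g)\in\D\times[-g_0,g_0]$. A \emph{solution on $I$} is a sequence $U_x=T_{[a,x)}(z)v$, $x\in I$, with $v\ne0$. Its weighted norm is $\cN_x=e^{-gx}\|U_x\|$. We call $I$ \emph{bad for $(z,g)$} if some solution on $I$ satisfies
\[
\#\Big\{x\in I:\ \cN_x\ge e^{-K}\max_{I}\cN\Big\}>C_3K^2\log n,
\]
and \emph{good} otherwise. The constant $C_3\ge1$ is fixed in the next lemma. Whether $I$ is bad depends only on $(V_x)_{x\in I}$.

\subsection{A fixed energy}

\begin{lem}\label{l:fixed}
If $C_3$ and $n$ are large, then $\PP[I\text{ is bad for }(z,g)]\le n^{-2}$, uniformly in $I$, $K$, $z$ and $g$.
\end{lem}

\begin{proof}
Let $j=\lceil C\log n\rceil$ be such that the bound in \eqref{e:angle}, with $t=j$, is at most $n^{-4}$. We may assume $b-a\ge2j$, since shorter intervals are good when $C_3$ is large. Let $U^+$ and $U^-$ be the solutions with $U^+_a=U^-_b=(1,0)^T$.

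If $x-a\ge j$, then $U^+_{x-j}$, $T_{[x-j,x)}$ and $U^-_x$ are independent. By \eqref{e:angle}, $d(U_x^+,U_x^-)\le\Lambda^{-j}$ has probability at most $n^{-4}$. Otherwise $b-x\ge j$, and the same holds by \eqref{e:refl}. So with probability at least $1-n^{-3}$,
\[
d(U^+_x,U^-_x)\ge\Lambda^{-j}\ge e^{-CK}\qquad\text{for all }x\in I .
\]
On this event every solution has the form $U=c_+U^++c_-U^-$. Let $\cN^\pm$ be the weighted norms of $c_\pm U^\pm$. Taking determinants with $U^\mp_x$, we find
\[
e^{-CK}\max(\cN^+_x,\cN^-_x)\le\cN_x\le2\max(\cN^+_x,\cN^-_x).
\]
Hence, if $\cN_x\ge e^{-K}\max_I\cN$, then for one of the two signs
\begin{equation}\label{e:pm}
e^{-gx}\|U^\pm_x\|\ge e^{-C'K}\max_{y\in I}e^{-gy}\|U_y^\pm\| .
\end{equation}
This condition no longer involves $c_\pm$.

By Proposition~\ref{p:mart} and \eqref{e:refl}, the logarithms of $e^{-gt}\|U^+_{a+t}\|$ and $e^{gt}\|U^-_{b-t}\|$ are within $O(1)$ of diffusive martingales with added drifts $\gamma(z)-g$ and $\gamma(z)+g$. By Lemma~\ref{l:near}, with probability at least $1-2n^{-3}$, at most $CK^2\log n$ sites satisfy \eqref{e:pm}.
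\end{proof}

\subsection{Elimination of the energy}
The dyadic intervals of generation $p$ are the nonempty sets $[i2^p,(i+1)2^p)\cap[0,n)\cap\Z$, for $0\le p\le\lceil\log_2n\rceil$.

We shall use the cylindrical decomposition theorem \cite[Chapters 5 and 11]{BPR06}. Given $s$ real polynomials of degree at most $D$ in $d$ variables, $\R^d$ can be partitioned into at most $(2sD)^{C_d}$ cells, on each of which all the polynomials have constant sign. Moreover, the projections of two cells onto the first $i$ coordinates are equal or disjoint, for every $i$.

\begin{lem}\label{l:elim}
There is $C>0$ such that, for $n$ large and each $p$, the following holds with probability at least $1-n^{-\kappa-2}$. For every $(z,g)\in\D\times[-g_0,g_0]$, fewer than $k=\lceil C\log n\rceil$ intervals of generation $p$ are bad for $(z,g)$.
\end{lem}

\begin{proof}
Let $E$ be the event that the conclusion fails, and let $V'$ be an independent copy of $V$. Let $E'$ be the event that, for some $(z,g)$, at least $k$ intervals are bad for the potential $V$ and none is bad for $V'$. Both events are semialgebraic in the potentials, hence measurable. Given $V\in E$, choose $(z,g)$ with $k$ bad intervals. By Lemma~\ref{l:fixed}, no interval is bad for $V'$ at this $(z,g)$ with probability at least $1-1/n$. Thus $\PP[E]\le2\PP[E']$.

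Fix $V$ and $V'$. The \emph{pattern} of $(z,g)$ is the list of the intervals which are bad for $V$, together with the list of those which are bad for $V'$. We claim that there are at most $n^{C_4}$ patterns, with $C_4$ absolute. Put $s=e^g$. For a solution on $I=\{a,\dots,b\}$, the inequality $\cN_x\ge e^{-K}\cN_y$ reads
\[
s^{2y}\|T_{[a,x)}(z)v\|^2-e^{-2K}s^{2x}\|T_{[a,y)}(z)v\|^2\ge0 .
\]
The left side is a polynomial of degree at most $5n$ in the seven real variables $(z,s,v)\in\C\times\R\times\C^2$. We use the same variable $v$ for all intervals and for both potentials. Together with $\|v\|^2$, this gives at most $2n^2+1$ polynomials. In a cylindrical decomposition of $\R^7$ adapted to them, the set of sign vectors obtained by varying $v$ depends only on the projected cell containing $(z,s)\in\R^3$. This set determines the pattern, which proves the claim.

Now exchange $V$ and $V'$ on each interval of generation $p$ independently with probability $1/2$. This preserves the law of $(V,V')$. A given pattern can realize $E'$ after the exchanges only if at least $k$ intervals are bad for exactly one of the two potentials, and all of these bad versions end up in $V$. This has probability at most $2^{-k}$. Hence $\PP[E]\le2n^{C_4}2^{-k}$, which is at most $n^{-\kappa-2}$ for $C$ large.
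\end{proof}

\subsection{Proof of Theorem~\ref{t:all}}
With probability at least $1-n^{-\kappa}$, the conclusion of Lemma~\ref{l:elim} holds for all generations and all integers $K\in[\log n,n]$. We work on this event. Let $\psi$ be a right eigenvector of $H_{n,g}$ with eigenvalue $z$. By \eqref{e:u} it defines a solution on $[0,n)$, with
\[
|\psi(x)|\le\cN_x\le(1+e^{g_0})\|\psi\|_\infty .
\]

Single sites are good, so the maximal good dyadic intervals form a partition of $[0,n)$. Each of them is the whole interval or a child of a bad one. There are thus at most $C\log^2n$ of them. Each contains at most $C_3K^2\log n$ sites with $\cN_x\ge e^{-K}\max_{[0,n)}\cN$, since the global maximum dominates the local one.

Therefore $\#S_{K-\log(1+e^{g_0})}(\psi)\le CK^2\log^3n$ for all integers $K\in[\log n,n]$. This gives \eqref{e:all} for real $K\in[\log n,\sqrt n]$, and for larger $K$ that bound is trivial. Left eigenvectors are obtained by changing $g$ into $-g$. \qed

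\section{Eigenvectors with nonreal eigenvalues}\label{s:curves}

We now assume \eqref{REAL}. Fix a small $\eta>0$ and a large $R$, and set
\[
\cK=\{z:\ |\Rea z|\le R,\ \eta\le\Ima z\le R\}.
\]
We arrange that $\cK$ contains all eigenvalues with $\Ima\lambda\ge\eta$, and that $z_0$ lies in its interior. Let $\cK'$ be the closed $\eta/2$-neighbourhood of $\cK$, and take $\D\supset\cK'$. Constants may depend on $\nu,g,\eta,R$.

We extend the potential $n$-periodically. An \emph{arc} is an integer interval $I=[a,b)$ of length at most $n$. The values of the potential on an arc are i.i.d.

\subsection{Floquet solutions}
Let $D_I(z)$ be the characteristic polynomial of the real symmetric tridiagonal matrix with diagonal $(V_x)_{x\in I}$ and off-diagonal entries $1$, with $D_\emptyset=1$. The first row of $T_{[a,b)}$ is $(D_{[a,b)},-D_{[a+1,b)})$, and its first column is $(D_{[a,b)},D_{[a,b-1)})^T$.

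For $R'$ large, the compact convex set
\[
\cC=\{r\in\C:\ \Ima r\ge\eta/2,\ |r|\le R'\}
\]
contains $z-V_x$ and is mapped into itself by $r\mapsto z-V_x-1/r$, for all $z\in\cK'$. By the three-term recursions, the ratios $D_{[a,b)}/D_{[a,b-1)}$ and $D_{[a,b)}/D_{[a+1,b)}$ belong to $\cC$. We also note that
\begin{equation}\label{e:cone}
\Ima(r'-1/r)\ge\eta/2,\qquad|r'-1/r|\le C\qquad\text{for }r,r'\in\cC .
\end{equation}

Let $u$ solve the recursion in \eqref{e:u}, with $r=u(a)/u(a-1)\in\cC$. Then all later ratios $u(x+1)/u(x)$ lie in $\cC$. With $r'=D_{[a,b)}/D_{[a+1,b)}$ we have $u(b)/u(a)=D_{[a,b)}\,(r'-1/r)/r'$, so that
\begin{equation}\label{e:uD}
\log|u(b)/u(a)|=\log|D_{[a,b)}(z)|+O(1).
\end{equation}
The random walk governing the eigenvectors is
\[
y_I(z)=\log|D_I(z)|-|I|\gamma(z),\qquad z\in\cK' .
\]
It has the following properties.
\begin{enumerate}
\item[(a)] By \eqref{e:uD}, $y_{I\cup I'}=y_I+y_{I'}+O(1)$ for adjacent intervals $I,I'$.
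\item[(b)] For fixed $z$ and $x$, the process $(y_{[x,x+t)}(z))_{0\le t\le n}$ is within $O(1)$ of the martingale of Proposition~\ref{p:mart}, started at $x$ with $v=(1,0)^T$. The process $(y_{[x-t,x)}(z))_{0\le t\le n}$ has the same law, since $D_I$ is unchanged when the potential on $I$ is reversed.
\item[(c)] The function $\gamma$ is the uniform limit of $n^{-1}\E\log|D_{[0,n)}|$ on $\cK'$, and the zeros of $D_I$ are real and bounded. So $\gamma$ and $y_I$ are harmonic inside $\cK'$, and $\partial\gamma/\partial\Ima z\ge c>0$ there.
\end{enumerate}

The next lemma is classical for periodic Jacobi matrices; the resulting eigenvalue equation is the one used in \cite{GK03}.

\begin{lem}\label{l:floquet}
For $z\in\cK'$, the matrix $T_{[0,n)}(z)$ has exactly one eigenvalue $\chi(z)$ of modulus greater than $1$. The corresponding solution, which satisfies $u(x+n)=\chi(z)u(x)$, has all its ratios $u(x+1)/u(x)$ in $\cC$.
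\end{lem}

\begin{proof}
The M\"obius map of $T_{[0,n)}$ sends $\cC$ into itself, so it has a fixed point there. This gives a solution with $u(x+n)=\chi u(x)$ and all ratios in $\cC$. The quantity $j_x=\Ima\big(u(x+1)\overline{u(x)}\big)$ is positive and satisfies $j_x=j_{x-1}+|u(x)|^2\Ima z$. Hence $|\chi|^2=j_n/j_0>1$. The other eigenvalue is $1/\chi$.
\end{proof}

By \eqref{e:u}, a point $\lambda\in\cK$ is an eigenvalue of $H_{n,g}$ if and only if $\chi(\lambda)=e^{ng}$. Its eigenspace is then spanned by $\psi(x)=e^{-gx}u(x)$, with $u$ as in the lemma. Putting $\mu=\gamma(\lambda)-g$, we deduce from \eqref{e:uD} that for every arc
\begin{equation}\label{e:psi}
\log\Big|\frac{\psi(b)}{\psi(a)}\Big|=y_{[a,b)}(\lambda)+(b-a)\mu+O(1),\qquad n\mu=-y_{[0,n)}(\lambda)+O(1).
\end{equation}
The second relation is the first one for the arc $[0,n)$.

\begin{proof}[Proof of Proposition~\ref{p:product}]
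By conjugation we may take $\lambda\in\cK$. The function $\tilde u(x)=e^{-gx}\varphi(x)$ solves the same recursion as $u$, with $\tilde u(x-n)=e^{ng}\tilde u(x)$. Lemma~\ref{l:floquet}, applied to the reflected potential, shows that $r=\tilde u(x)/\tilde u(x+1)$ lies in $\cC$. So does $r'=u(x+1)/u(x)$. The Wronskian
\[
u(x+1)\tilde u(x)-u(x)\tilde u(x+1)=\varphi(x)\psi(x)\,(r'-1/r)
\]
is nonzero and independent of $x$, and we normalize it to $1$. By \eqref{e:cone}, $|\varphi(x)\psi(x)|\le C$ and $\Ima(\varphi(x)\psi(x))\le-c$. Hence $cn\le|\sum_y\varphi(y)\psi(y)|\le Cn$, which gives the stated bounds. The eigenspace is a line and this sum is nonzero, so $\lambda$ is simple.
\end{proof}

\subsection{Tightness}
We write $\|y_I\|=\sup_\cK(|y_I|+|\nabla y_I|)$.

\begin{lem}\label{l:tight}
For every nonempty arc $I$ and $s>0$, we have $\PP[\|y_I\|\ge s\sqrt{|I|}]\le Ce^{-cs^2}$. Moreover $\E\max_I\|y_I\|^2\le Cn$, where the maximum runs over all arcs.
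\end{lem}

\begin{proof}
By the interior estimates for harmonic functions, $\|y_I\|$ is at most a constant times the average of $|y_I|$ over $\cK'$. By (b) and Azuma's inequality, $\E\exp(c\,y_I(z)^2/|I|)\le C$ for $z\in\cK'$ and small $c$. Jensen's inequality now gives the first bound.

By (a) and periodicity, $\max_I|y_I(z)|\le3\max_{t\le n}|y_{[0,t)}(z)|+C$. The second bound follows from Doob's inequality, after averaging over $\cK'$.
\end{proof}

We can now replace the random eigenvalue $\lambda_n$ by the deterministic point $z_0$.

\begin{lem}\label{l:freeze}
For every $\varepsilon>0$ there is $L\ge1$ such that, for $n$ large, the following holds with probability at least $1-\varepsilon$. We have $|\lambda_n-z_0|\le L/\sqrt n$, the number $\mu=\gamma(\lambda_n)-g$ satisfies $|\mu|\le L/\sqrt n$, and for every arc
\begin{equation}\label{e:freeze}
\Big|\log\Big|\frac{\psi_n(b)}{\psi_n(a)}\Big|-y_{[a,b)}(z_0)-(b-a)\mu\Big|\le L .
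\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{l:tight}, the event $\max_I\|y_I\|\le L_0\sqrt n$ has probability at least $1-\varepsilon$ for some $L_0\ge1$. We work on this event.

The eigenvalue $\chi(z)$ is simple, hence holomorphic inside $\cK'$. Let $F$ be a holomorphic logarithm of $e^{-ng}\chi$ with $|\Ima F(z_0)|\le\pi$. Its zeros in $\cK$ are eigenvalues of $H_{n,g}$. By \eqref{e:uD}, $\Rea F=n(\gamma-g)+y_{[0,n)}+O(1)$, where the remainder is harmonic. Hence $|F(z_0)|\le CL_0\sqrt n$, and $F'=2n\partial_z\gamma+O(L_0\sqrt n)$ on $\cK$. On the circle $|z-z_0|=L_1/\sqrt n$ we get
\[
|F(z)-2n\partial_z\gamma(z_0)(z-z_0)|\le CL_0\sqrt n+C(L_1^2+L_0L_1).
\]
By (c), the linear term has modulus at least $cL_1\sqrt n$ on this circle. If $L_1/L_0$ and then $n$ are large, Rouch\'e's theorem gives a zero of $F$ inside the circle.

Thus $|\lambda_n-z_0|\le L_1/\sqrt n$, and $|y_I(\lambda_n)-y_I(z_0)|\le L_0L_1$ for all arcs. The remaining statements follow from \eqref{e:psi}.
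\end{proof}

In the next two subsections we write $y_I=y_I(z_0)$.

\subsection{Weak convergence to the Brownian bridge}

\begin{proof}[Proof of Theorem~\ref{t:bridge}]
Apply \eqref{e:freeze} to the arcs $[0,x)$ and $[0,n)$, and eliminate $\mu$. With probability at least $1-\varepsilon$,
\[
\max_{0\le x\le n}\Big|\log\Big|\frac{\psi_n(x)}{\psi_n(0)}\Big|-\Big(y_{[0,x)}-\frac xn\,y_{[0,n)}\Big)\Big|\le2L .
\]
By (b) and Proposition~\ref{p:mart}, $n^{-1/2}y_{[0,nt)}$ converges in distribution to $\sigma(z_0)W_t$. As $\varepsilon$ is arbitrary, this proves the convergence for $\psi_n$. By Proposition~\ref{p:product},
\[
\log\Big|\frac{\varphi_n(x)}{\varphi_n(0)}\Big|=-\log\Big|\frac{\psi_n(x)}{\psi_n(0)}\Big|+O(1),\qquad
\log\cond(\lambda_n)=\log\frac{\max|\psi_n|}{\min|\psi_n|}+O(\log n).
\]
The other statements follow.
\end{proof}

\subsection{Decay away from the maximum}

\begin{proof}[Proof of Theorem~\ref{t:decay}]
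Let $\mathcal G$ be the event of Lemma~\ref{l:freeze}, and put $f(t)=L+Lt/\sqrt n$. Choose $\ell=\lfloor cn\rfloor\le n/3$, with $c=c(L)$ so small that $f$ satisfies \eqref{e:slow}. Below, constants may depend on $L$. By (b), Lemma~\ref{l:barrier} applies to the processes $\pm y$ after adding a constant to the barrier.

On $\mathcal G\cap\{x_n=x\}$, the estimate \eqref{e:freeze} gives
\begin{equation}\label{e:twosides}
y_{[x,x+t)}\le f(t),\qquad-y_{[x-t,x)}\le f(t)\qquad\text{for }0\le t\le n .
\end{equation}

1. \emph{Intermediate distances.} Let $r\le\ell/2$ be a power of $2$, and set $h_r=\sqrt{2r}/\log^2(2+r)$. Suppose in addition that $|\psi_n(x+d)|\ge e^{-h_r}|\psi_n(x)|$ for some $d\in[r,2r]$. Let $\tau$ be the first $t\ge r$ such that $y_{[x,x+t)}\ge-h_r-f(2r)$. It is a stopping time for the potential read forwards from $x$, and $\tau\le2r$ by \eqref{e:freeze}. By \eqref{e:twosides}, the following three events occur:
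\begin{enumerate}
\item[(i)] $-y_{[x-t,x)}\le f(t)$ for all $t\le\ell$;
\item[(ii)] $y_{[x,x+t)}\le f(t)$ for all $t\le r$;
\item[(iii)] $\tau\le2r$, and $y_{[x,x+\tau+t)}-y_{[x,x+\tau)}\le h_r+2f(2r)+Lt/\sqrt n$ for all $t\le\ell$.
\end{enumerate}
Event (i) is independent of the other two, since $3\ell\le n$. Event (ii) is determined before time $\tau$. Applying Lemma~\ref{l:barrier} three times, the last time conditionally on the past of $\tau$, we bound the probability of their intersection by
\[
\frac C{\sqrt\ell}\cdot\frac C{\sqrt r}\cdot\frac{C(h_r+f(2r))}{\sqrt\ell}\le\frac Cn\Big(\frac1{\log^2(2+r)}+\sqrt{\frac rn}\Big).
\]
The sites $x-d$ are treated in the same way, exchanging the two processes in \eqref{e:twosides}.

Sum over the $n$ values of $x$, and over the powers of two $r\in[r_0,\delta n]$, where $r_0\geq 2$ is a power of two and $\delta n\le\ell/2$. The total is at most $C(1/\log r_0+\sqrt\delta)$, which is less than $\varepsilon$ for $r_0$ large and $\delta$ small. We have $h_r\ge\sqrt d/\log^2(2+d)$ for $d\in[r,2r]$. So on $\mathcal G$, outside an event of probability $\varepsilon$, the required bound holds with constant $1$ at all distances $d\in[r_0,\delta n]$.

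2. \emph{The remaining distances.} The bridge has a unique maximum on the circle. By Theorem~\ref{t:bridge} and Skorokhod's representation, there is $c>0$ such that, for $n$ large and with probability at least $1-\varepsilon$,
\[
|\psi_n(x)|\le e^{-c\sqrt n}|\psi_n(x_n)|\qquad\text{whenever }\operatorname{dist}(x,x_n)\ge\delta n .
\]
For large $n$ this is stronger than the required bound. The distances $d<r_0$ are absorbed in $C_\varepsilon$. This proves the decay with probability at least $1-3\varepsilon$, and $\varepsilon$ is arbitrary. Summing over $x$ gives $\|\psi_n\|_2\le C\|\psi_n\|_\infty\le C\|\psi_n\|_4$ on the same event, so $\PR(\psi_n)$ is tight.
\end{proof}

\subsection{The common localization set}

\begin{proof}[Proof of Theorem~\ref{t:common}]
Conjugate eigenvalues have conjugate eigenvectors, so it is enough to consider $\lambda\in\cK$. By Lemma~\ref{l:tight}, with probability at least $1-n^{-1}$,
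\begin{equation}\label{e:good}
\|y_I\|\le C\sqrt{|I|\log n}\qquad\text{for all arcs }I .
\end{equation}
On this event, \eqref{e:psi} shows that every eigenvalue $\lambda\in\cK$ satisfies $|\gamma(\lambda)-g|\le C\sqrt{(\log n)/n}$.

Put $\delta=c_2(\log n)^{-3/2}$ and $\ell=\lfloor c_2n/\log n\rfloor$, where $c_2>0$ is small. For large $n$, these eigenvalues lie in the set $\{z\in\cK:|\gamma(z)-g|\le\delta\}$. Since $\gamma$ is Lipschitz on $\cK$ and satisfies (c), this set meets each vertical strip of width $\delta$ in a set of diameter $O(\delta)$. It therefore has a deterministic $\delta$-net $Z\subset\cK$ with $\#Z\le C/\delta$.

Let $\psi$ be an eigenvector with eigenvalue $\lambda\in\cK$, and choose $z\in Z$ with $|z-\lambda|\le\delta$. If $x\in S_{\kappa\log n}(\psi)$, then \eqref{e:psi} and \eqref{e:good} give
\begin{equation}\label{e:X}
y_{[x,x+t)}(z)\le f(t),\qquad-y_{[x-t,x)}(z)\le f(t)\qquad\text{for all }t\le\ell,
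\end{equation}
with the barrier
\[
f(t)=\kappa\log n+C+C\delta\sqrt{t\log n}+Ct\sqrt{(\log n)/n}.
\]
For this $f$, the sum in \eqref{e:slow} is at most
\[
C\delta(\log n)^{3/2}+C\sqrt{\ell(\log n)/n}\le C(c_2+\sqrt{c_2}),
\]
so \eqref{e:slow} holds if $c_2$ is small enough.

Let $\mathcal X$ be the set of sites $x$ which satisfy \eqref{e:X} for some $z\in Z$. On the event \eqref{e:good}, it contains all the sets $S_{\kappa\log n}(\psi)$ under consideration. For fixed $x$ and $z$, the two conditions in \eqref{e:X} involve disjoint arcs and are independent. Lemma~\ref{l:barrier} yields
\[
\E\,\#\mathcal X\le n\cdot\frac C\delta\cdot\frac{C\log^2n}\ell\le C(\log n)^{9/2}.
\]
By Markov's inequality, $\#\mathcal X\le\log^5n$ with probability at least $1-C(\log n)^{-1/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BVZ23} A.~Basak, M.~Vogel and O.~Zeitouni, \emph{Localization of eigenvectors of non-Hermitian banded noisy Toeplitz matrices}, Probab. Math. Phys. \textbf{4} (2023); arXiv:2103.17148.

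\bibitem{BPR06} S.~Basu, R.~Pollack and M.-F.~Roy, \emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.

\bibitem{BQ16} Y.~Benoist and J.-F.~Quint, \emph{Random Walks on Reductive Groups}, Springer, 2016.

\bibitem{BG00} J.~Bourgain and M.~Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. \textbf{152} (2000), 835--879.

\bibitem{Br71} B.~M.~Brown, \emph{Martingale central limit theorems}, Ann. Math. Statist. \textbf{42} (1971), 59--66.

\bibitem{CKM87} R.~Carmona, A.~Klein and F.~Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. \textbf{108} (1987), 41--66.

\bibitem{Fu63} H.~Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. \textbf{108} (1963), 377--428.

\bibitem{GK00} I.~Ya.~Goldsheid and B.~A.~Khoruzhenko, \emph{Eigenvalue curves of asymmetric tridiagonal random matrices}, Electron. J. Probab. \textbf{5} (2000), no.~16, 1--28.

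\bibitem{GK03} I.~Ya.~Goldsheid and B.~A.~Khoruzhenko, \emph{Regular spacings of complex eigenvalues in the one-dimensional non-Hermitian Anderson model}, Comm. Math. Phys. \textbf{238} (2003), 505--524.

\bibitem{GS18} I.~Goldsheid and S.~Sodin, \emph{Real eigenvalues in the non-Hermitian Anderson model}, Ann. Appl. Probab. \textbf{28} (2018), 3075--3093.

\bibitem{Go84} A.~O.~Golosov, \emph{Localization of random walks in one-dimensional random environments}, Comm. Math. Phys. \textbf{92} (1984), 491--506.

\bibitem{Gor69} M.~I.~Gordin, \emph{The central limit theorem for stationary processes}, Dokl. Akad. Nauk SSSR \textbf{188} (1969), 739--741.

\bibitem{HN96} N.~Hatano and D.~R.~Nelson, \emph{Localization transitions in non-Hermitian quantum mechanics}, Phys. Rev. Lett. \textbf{77} (1996), 570--573.

\bibitem{HN98} N.~Hatano and D.~R.~Nelson, \emph{Non-Hermitian delocalization and eigenfunctions}, Phys. Rev. B \textbf{58} (1998), 8384--8390.

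\bibitem{KR26} K.~Kawabata and S.~Ryu, \emph{Non-Hermitian disordered systems}, arXiv:2603.20393.

\bibitem{KS80} H.~Kunz and B.~Souillard, \emph{Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires}, Comm. Math. Phys. \textbf{78} (1980), 201--246.

\bibitem{LP82} \'E.~Le Page, \emph{Th\'eor\`emes limites pour les produits de matrices al\'eatoires}, Lecture Notes in Math. \textbf{928}, Springer, 1982, 258--303.

\bibitem{LZZ26} B.~Li, S.~Zhang and R.~Zhang, \emph{Non-Hermitian delocalization realizes random Dirac criticality in one dimension}, arXiv:2606.12089.

\bibitem{Lo25} S.~Longhi, \emph{Erratic non-Hermitian skin localization}, Phys. Rev. Lett. \textbf{134} (2025), 196302.

\bibitem{Si98} P.~G.~Silvestrov, \emph{Localization in an imaginary vector potential}, Phys. Rev. B \textbf{58} (1998), R10111; arXiv:cond-mat/9802219.

\bibitem{TCE01} L.~N.~Trefethen, M.~Contedini and M.~Embree, \emph{Spectra, pseudospectra, and localization for random bidiagonal matrices}, Comm. Pure Appl. Math. \textbf{54} (2001), 595--623.

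\bibitem{VC71} V.~N.~Vapnik and A.~Ya.~Chervonenkis, \emph{On the uniform convergence of relative frequencies of events to their probabilities}, Theory Probab. Appl. \textbf{16} (1971), 264--280.

\end{thebibliography}

\end{document}
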